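\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hl}{H^1_{\rm loc}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\allowdisplaybreaks

\begin{document}

\title{Continuity and Harnack inequality for harmonic functions on stationary varifolds of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Laplacian on a stationary varifold of codimension one in a Riemannian manifold. Continuity of harmonic functions and the Harnack inequality are known for area-minimizing boundaries, and more generally at points which satisfy an indecomposability condition. We prove both on every stationary integral varifold of codimension one, with no assumption on stability, multiplicity or the singular set. The main step is a H\"older estimate for the Dirichlet problem, in the ambient distance, whose constant does not depend on the varifold. We obtain it by approximating the Laplacian with ambient operators of non-divergence form and by coupling two points which move at different speeds.
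\end{abstract}

{\bf 2020 AMS Classification Numbers:} 49Q20, 53A10, 35B65, 35J70, 60J60.

\section{Introduction and main result}\label{sec:intro}

Let $(M,g)$ be a smooth Riemannian manifold without boundary, of dimension $n+1$ with $n\geq 2$, and let $V$ be a rectifiable $n$-varifold in $M$. Denote its weight measure by $\mu$, the support of $\mu$ by $\Sigma$, and the orthogonal projection onto the approximate tangent plane at $x$ by $P_x$. For a smooth function $f$ and a smooth vector field $Z$ on $M$ put
\[
\nabla^V f:=P\nabla f,\qquad \dv_V Z:=\tr(P\nabla Z),\qquad \Delta_V f:=\tr(P\nabla^2f).
\]
We always assume that $V$ is stationary, i.e.
\begin{equation}\label{ass:stat}
\int \dv_V Z\,d\mu=0\quad\mbox{for every smooth $Z$ with compact support.}
\end{equation}
For an open set $\Omega\subset M$, let $\Hl(\Omega)$ be the set of $u\in L^2_{\rm loc}(\Omega,\mu)$ for which there are $f_j\in C^\infty(\Omega)$ such that $f_j\to u$ and $\nabla^Vf_j$ converges, both in $L^2_{\rm loc}(\Omega,\mu)$. By (\ref{ass:stat}) the limit $\nabla^Vu$ of the gradients is determined by $u$, and
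\begin{equation}\label{eq:ibp}
\int\langle\nabla^Vu,Z\rangle\,d\mu=-\int u\,\dv_VZ\,d\mu
\end{equation}
for smooth $Z$ with compact support in $\Omega$. This is the Sobolev space studied by Menne \cite{Me}. For relatively compact $\Omega$, let $H^1_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the norm $(\|u\|_2^2+\|\nabla^Vu\|_2^2)^{1/2}$. Consider the equation
\begin{equation}\label{PDE}
\Delta_Vu=h\quad\mbox{in }\Omega ,
\end{equation}
which means that $u\in\Hl(\Omega)$ and $\int\langle\nabla^Vu,\nabla^V\varphi\rangle d\mu=-\int h\varphi\,d\mu$ for all $\varphi\in C_c^\infty(\Omega)$. When $h=0$ we call $u$ harmonic. The problem treated here is whether harmonic functions are continuous across the singular set of $V$, and whether they satisfy the Harnack inequality.

One half of the De Giorgi--Moser theory holds on every stationary integral varifold. The Sobolev inequality of Allard \cite{Al} and Michael and Simon \cite{MS} is available, and so harmonic functions are locally bounded. The other half is usually derived from a Poincar\'e inequality which is uniform over small scales. Bombieri and Giusti \cite{BG} proved such an inequality, and with it the Harnack inequality and H\"older continuity, on area-minimizing boundaries. Their proof rests on the fact that these boundaries cannot be decomposed. Guo \cite[Theorem 3.8]{Gu} extended the result to stationary varifolds, at the points which satisfy an indecomposability condition. This covers stable hypersurfaces which stay away from higher multiplicity. For smooth minimal disks of any codimension with an area bound, Colding and Minicozzi \cite{CM} obtained a uniform H\"older estimate.

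On a general stationary varifold this route is not available. A tangent cone may be a plane of higher multiplicity or a union of planes, and the Poincar\'e constant degenerates already along shrinking catenoids. The structure theory of the singular set does not answer the question either. In Euclidean space this set has dimension at most $n-1$ according to the recent preprint \cite{OA}, but sets of that size can have positive capacity and can disconnect the regular part. To our knowledge, both the continuity and the Harnack inequality have remained open in the general case.

We prove both in codimension one. Besides (\ref{ass:stat}) we only assume that the density satisfies
\begin{equation}\label{ass:dens}
\Theta^n(\mu,x)\geq 1\quad\mbox{for $\mu$-a.e. }x,
\end{equation}
which is true for every integral varifold. The main theorem is the following.

\begin{thm}\label{thm:main}
Assume (\ref{ass:stat}) and (\ref{ass:dens}), and let $\Omega\subset M$ be open.
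\begin{enumerate}
\item[\rm (i)] If $h\in L^\infty_{\rm loc}(\Omega,\mu)$, then every solution of (\ref{PDE}) has a representative which is continuous on $\Sigma\cap\Omega$.
\item[\rm (ii)] If $\Sigma\cap\Omega$ is connected and $K\subset\Sigma\cap\Omega$ is compact, then there is a constant $C$ depending on $V$, $\Omega$ and $K$ such that
\[
\sup_Ku\leq C\inf_Ku
\]
for every nonnegative harmonic function $u$ in $\Omega$.
\end{enumerate}
\end{thm}

Each hypothesis is needed for (i). In codimension two, take two planes in $\R^4$ which meet at one point. A point has capacity zero, so the indicator function of one plane is harmonic, and it is discontinuous. Two tangent spheres in $\R^3$ show in the same way that (\ref{ass:stat}) cannot be weakened to bounded mean curvature. Without (\ref{ass:dens}), take the planes $\{x_{n+1}=1/j\}$ with multiplicities $2^{-j}$, and let $u=(-1)^j$ on the $j$-th plane.

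The dependence of $C$ on $V$ cannot be replaced by a dependence on the mass. On a catenoid with a small neck in the unit ball, the functions $a+bx_3$ violate every uniform Harnack inequality and every uniform interior modulus of continuity. For the Dirichlet problem, however, there is an estimate which is uniform over all stationary varifolds.

\begin{thm}\label{thm:holder}
Let $p\in M$ and $0<\alpha<1/n$. There is $R_0>0$, depending only on $(M,g)$, $p$ and $\alpha$, with the following property. Let $V$ satisfy (\ref{ass:stat}), let $R\leq R_0$, $B=B_R(p)$ and $f\in C^\infty(M)$. Then there is a unique $v\in f+H^1_0(B)$ which is harmonic in $B$, and it has a representative such that
\begin{equation}\label{eq:holder}
|v(x)-v(y)|\leq 10\,R^{1-\alpha}\sup_B|\nabla f|\;d(x,y)^\alpha,\qquad x,y\in\overline B .
\end{equation}
If $M$ is an open subset of $\R^{n+1}$, the same holds with $\alpha=1/n$ whenever $\overline{B_{3R}(p)}\subset M$.
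\end{thm}

Here $d$ is the distance of $M$. Thus (\ref{eq:holder}) compares the values of $v$ on different sheets, and it has content even for smooth embedded minimal hypersurfaces, since neither area nor curvature enters. We do not prove that an arbitrary local solution is H\"older continuous. Also, unlike \cite{BG} and \cite{Gu}, we treat only the Laplacian and not operators with measurable coefficients.

The key method is coupling by reflection, due to Lindvall and Rogers \cite{LR} and used on manifolds by Kendall \cite{Ke} and Cranston \cite{Cr}. We apply it in its analytic form, the two-point maximum principle of Ishii and Lions \cite{IL}. The closest earlier use is by Neel \cite{Ne}, who coupled Brownian motions on two minimal surfaces in $\R^3$. For his coupling the distance is compared with a two-dimensional Bessel process, which just fails to reach zero. Our observation is that for an elliptic equation the two points need not move at the same speed. With a ratio of speeds which depends on the two tangent planes, the power $1/n$ of the distance has nonpositive drift. Random time changes were used in derivative estimates for degenerate diffusions by Krylov \cite{Kr}.

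Theorem \ref{thm:main} shows that Brownian motion on $V$ can be started from every point, singular or not.

\begin{cor}\label{cor:heat}
Assume (\ref{ass:stat}) and (\ref{ass:dens}), and suppose that $M$ is compact and $\Sigma$ is connected. Then $\Delta_V$ has discrete spectrum, the eigenvalue $0$ is simple, and all eigenfunctions are continuous. The semigroup $e^{t\Delta_V}$ has a continuous and strictly positive kernel on $(0,\infty)\times\Sigma\times\Sigma$. It is a Feller semigroup on $C(\Sigma)$ and has the strong Feller property.
\end{cor}

Theorem \ref{thm:main} also contains the strong maximum principle of Ilmanen \cite{Il}; see Remark \ref{rem:ilm}. The sharp form of that principle is due to Wickramasekera \cite[Theorem 19.1]{Wi}. Our proof uses no regularity theory for minimal hypersurfaces.

The paper is organized as follows. In Section \ref{sec:approx} we replace $\Delta_V$ by smooth elliptic operators on $M$ which are of non-divergence form and are almost of divergence form. In Section \ref{sec:est} we prove the inequality which defines the coupling, and recall some integral estimates. In Section \ref{sec:reg} we obtain the H\"older estimate for the smooth operators. In Section \ref{sec:proof} we return to the varifold and prove the results above.

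We write $B_r(x)$ for open geodesic balls of $M$ and $dz$ for the Riemannian volume. A hyperplane is identified with the orthogonal projection onto it. We use the usual chain rule and truncation properties in $\Hl$ without comment (see \cite{Me}). Locally Lipschitz functions belong to $\Hl$. By Mazur's lemma, so does any $L^2_{\rm loc}$-limit of functions in $\Hl$ whose gradients are bounded in $L^2_{\rm loc}$.

\section{Approximation by operators of non-divergence form}\label{sec:approx}

Fix $p\in M$, and write $B_r=B_r(p)$ and $\rho=d(\cdot,p)$. Choose $R_1>0$ and $K_0\geq0$ with the following properties. The ball $\overline{B_{3R_1}}$ is compact. Any two of its points are joined by a unique minimizing geodesic, which stays in it and depends smoothly on the end points. On this ball the sectional curvatures are bounded by $K_0$ in absolute value, and
\begin{equation}\label{eq:hess}
g\leq\nabla^2d(\cdot,z)^2\leq 3g,\qquad z\in\overline{B_{3R_1}}.
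\end{equation}
Let $R\leq R_1$ and $B=B_R$. For $\varphi\in C_c^\infty(B)$, (\ref{ass:stat}) with $Z=\varphi^2\nabla\rho^2$ gives $n\|\varphi\|_2^2\leq4R\|\varphi\|_2\|\nabla^V\varphi\|_2$. Hence
\begin{equation}\label{eq:poin}
\|\varphi\|_{L^2(\mu)}\leq2R\|\nabla^V\varphi\|_{L^2(\mu)},\qquad\varphi\in H^1_0(B).
\end{equation}

Let $\eta\geq0$ be a smooth function on $[0,\infty)$ which is constant near $0$, vanishes on $[1,\infty)$, and satisfies $\int_{\R^{n+1}}\eta(|z|)dz=1$. For $0<\delta<R/2$ put
\[
k(x,z):=\delta^{-n-1}\eta(d(x,z)/\delta).
\]
Then $\int k(x,z)dz\to1$ as $\delta\to0$, uniformly in $x$. Let $\Pi_{xz}:T_xM\to T_zM$ be parallel transport along the minimizing geodesic. For $z\in B_{5R/2}$ define
\[
a_\delta(z):=\sqrt\delta\,I+\int k(x,z)\,\Pi_{xz}P_x\Pi_{zx}\,d\mu(x),\qquad m_\delta(z):=\int k(x,z)\,d\mu(x).
\]
The tensor $a_\delta$ is smooth and $a_\delta\geq\sqrt\delta\,I$. In this section $C$ may depend on $V$ and $R$, but not on $\delta$. The monotonicity formula \cite[\S17]{Si}, applied after a local isometric embedding of $M$, gives $\mu(B_\delta(z))\leq C\delta^n$. Therefore
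\begin{equation}\label{eq:m}
m_\delta\leq C/\delta,\qquad\int_{B_{5R/2}}m_\delta\,dz\leq C.
\end{equation}

\begin{lem}\label{lem:approx}
The following assertions hold.
\begin{enumerate}
\item[\rm (i)] If $H$ is a symmetric endomorphism of $T_zM$ and $\tr(a_\delta(z)H)=0$, then there are hyperplanes $P,Q\subset T_zM$ with $\tr(PH)\geq0\geq\tr(QH)$.
\item[\rm (ii)] For a continuous symmetric tensor field $H$ with compact support in $B$, we have $\int\tr(a_\delta H)dz\to\int\tr(PH)d\mu$ as $\delta\to0$.
\item[\rm (iii)] $\int_B|\dv a_\delta|^2dz\leq C\delta$.
\item[\rm (iv)] For a Lipschitz function $u$ on $B_{3R}$, the smooth function $J_\delta u(x):=\int k(x,z)u(z)dz$ satisfies
\[
\int_{B_{2R}}|\nabla^VJ_\delta u|^2d\mu\leq C\int_{B_{5R/2}}\langle a_\delta\nabla u,\nabla u\rangle\,dz+C\delta^2\sup|u|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For an orthonormal basis $(e_i)$ we have $I=\frac1n\sum_{i=1}^{n+1}(I-e_i\otimes e_i)$. So $a_\delta(z)$ is the integral of hyperplanes against a nonzero positive measure, and (i) follows. Assertion (ii) follows from Fubini's theorem and the uniform continuity of $H$.

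For the rest we use two facts. By the first variation of distance,
\begin{equation}\label{eq:gauss}
\nabla_zk=-\Pi_{xz}\nabla_xk .
\end{equation}
For a unit vector $w\in T_xM$, the field $W(z)=\Pi_{xz}w$ satisfies $\nabla W(x)=0$, and hence $|\nabla W|\leq C\delta$ on $B_\delta(x)$. The same is true with the roles of $x$ and $z$ exchanged.

Let $w_1,\dots,w_n$ be an orthonormal basis of $P_x$ and $W_i(z)=\Pi_{xz}w_i$. Fix $z$ and a unit vector $v\in T_zM$, and put $Y(x)=\Pi_{zx}v$. By (\ref{eq:gauss}),
\begin{align*}
\Big\langle\dv_z\Big(k\sum_iW_i\otimes W_i\Big),v\Big\rangle
&=\sum_i\langle W_i,\nabla_zk\rangle\langle W_i,v\rangle+O(\delta)k\\
&=-\langle P_x\nabla_xk,Y\rangle+O(\delta)k=-\dv_V(kY)+O(\delta)k .
\end{align*}
Integrating in $x$ and using (\ref{ass:stat}), we get $|\dv a_\delta|\leq C\delta m_\delta$. Together with (\ref{eq:m}) this gives (iii).

By (\ref{eq:gauss}) and integration by parts in $z$,
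\[
\langle w_i,\nabla J_\delta u(x)\rangle=\int k\langle W_i,\nabla u\rangle\,dz+\int k\,u\dv W_i\,dz .
\]
We apply the Cauchy--Schwarz inequality, sum over $i$ and integrate in $x$. This gives (iv).
\end{proof}

\section{Estimates}\label{sec:est}

The first lemma describes the coupling. One point moves in a hyperplane $P$ with speed $\lambda$, the other moves in $Q$ with speed $\kappa$, and $e$ is the direction between them.

\begin{lem}\label{lem:coupling}
Let $P$ and $Q$ be hyperplanes in a Euclidean space of dimension $n+1$, and let $e$ be a unit vector. There are $\lambda,\kappa>0$ and orthonormal bases $(p_i)$ of $P$ and $(q_i)$ of $Q$ such that the vectors $\zeta_i=\lambda p_i-\kappa q_i$ satisfy
\begin{equation}\label{eq:coupling}
\sum_{i=1}^n|\zeta_i|^2\leq\Big(2-\frac1n\Big)\sum_{i=1}^n\langle e,\zeta_i\rangle^2 .
\end{equation}
\end{lem}

\begin{proof}
In this proof put $\alpha=1/n$, $\beta=1-\alpha$, $\gamma=2-\alpha$ and $T=I-\gamma\,e\otimes e$. Let $\nu,\nu'$ be unit normals of $P,Q$, and put
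\[
a=\langle\nu,e\rangle,\quad b=\langle\nu',e\rangle,\quad c=\langle\nu,\nu'\rangle,\quad \tau=1-c^2,\quad A=\alpha+\gamma a^2,\quad A'=\alpha+\gamma b^2 .
\]
Then $\tr(PT)=n-2+A$ and $\tr(QT)=n-2+A'$, and both are positive. Take $\lambda^2=\tr(QT)$ and $\kappa^2=\tr(PT)$. By the singular value decomposition of the bilinear form $\langle\cdot,T\cdot\rangle$ on $P\times Q$, we can choose the bases so that $\sum_i\langle p_i,Tq_i\rangle$ equals the sum $s$ of its singular values. Then
\[
\sum_i\langle\zeta_i,T\zeta_i\rangle=2\lambda\kappa(\lambda\kappa-s).
\]
So it suffices to show that
\begin{equation}\label{eq:goal}
s^2\geq(n-2+A)(n-2+A').
\end{equation}

Let $F$ be a three-dimensional subspace containing $e,\nu,\nu'$. We have $F^\perp\subset P\cap Q$, and $T$ preserves $F$ and is the identity on $F^\perp$. Hence $s=n-2+s_0$ with $s_0=\sigma_1+\sigma_2$, where $\sigma_1,\sigma_2$ are the singular values on $(P\cap F)\times(Q\cap F)$. On $F$ we have $T^2=I-\alpha\gamma\,e\otimes e$, and the cofactor matrix of $T$ is $\gamma\,e\otimes e-\beta I$. Therefore
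\begin{align*}
\sigma_1^2+\sigma_2^2&=\tr_F(T^2)-|T\nu|^2-|T\nu'|^2+\langle\nu,T\nu'\rangle^2=\beta^2+\alpha\gamma(a^2+b^2)+(c-\gamma ab)^2,\\
\sigma_1\sigma_2&=|\gamma ab-\beta c|\geq c(\gamma ab-\beta c).
\end{align*}
Adding twice the second line to the first, we obtain
\begin{equation}\label{eq:s1}
s_0^2\geq AA'+(1-2\alpha)\tau .
\end{equation}

Next, choose orthonormal vectors $f_+,f_-$ such that $\nu$ and $\nu'$ equal $\sqrt{(1+c)/2}\,f_+\pm\sqrt{(1-c)/2}\,f_-$, and put $\omega_\pm=\gamma\langle e,f_\pm\rangle^2$. Then $0\leq\omega_++\omega_-\leq\gamma$, and $S:=(A+A')/2$ satisfies
\[
S=\alpha+\tfrac12\big[(1+c)\omega_++(1-c)\omega_-\big],\qquad S^2-AA'=\tau\,\omega_+\omega_- .
\]
By (\ref{eq:s1}),
\begin{align*}
s_0^2-\Big(S-\frac{\alpha\tau}2\Big)^2&\geq\tau\Big[1-2\alpha-\omega_+\omega_-+\alpha S-\frac{\alpha^2\tau}4\Big]\\
&=\tau\Big[\beta^2-\Big(\omega_+-\frac{\alpha(1-c)}2\Big)\Big(\omega_--\frac{\alpha(1+c)}2\Big)\Big].
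\end{align*}
The sum of the two factors in the last product lies in $[-\alpha,2\beta]\subset[-2\beta,2\beta]$. So the product is at most $\beta^2$, and
\begin{equation}\label{eq:s2}
s_0\geq S-\alpha\tau/2 .
\end{equation}
Finally, (\ref{eq:s1}) and (\ref{eq:s2}) give
\[
s^2-(n-2+A)(n-2+A')=(s_0^2-AA')+2(n-2)(s_0-S)\geq(1-n\alpha)\tau=0 .
\]
This is (\ref{eq:goal}).
\end{proof}

\begin{rem}
Take $e\in P$ and $Q=e^\perp$, and let $T=I-(2-\alpha)e\otimes e$ with $0<\alpha<1$. The minimum of $\sum_i\langle\zeta_i,T\zeta_i\rangle$ over the bases is $(n-2+\alpha)\lambda^2+n\kappa^2-2(n-1)\lambda\kappa$. It can be made nonpositive only if $\alpha\leq1/n$, so the constant in (\ref{eq:coupling}) is optimal. For $\lambda=\kappa$ it is positive for every $\alpha>0$, so the different speeds are necessary.
\end{rem}

The second lemma collects known facts. A function $w\in\Hl$ is called subharmonic if $\int\langle\nabla^Vw,\nabla^V\varphi\rangle d\mu\leq0$ for all test functions $\varphi\geq0$.

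\begin{lem}\label{lem:known}
Assume (\ref{ass:stat}) and (\ref{ass:dens}). Let $U\subset M$ be open and relatively compact, and put $\chi=n/(n-1)$. There is $C$ such that the following hold.
\begin{enumerate}
\item[\rm (i)] $\|\varphi\|_{L^\chi(\mu)}\leq C\int(|\nabla^V\varphi|+|\varphi|)\,d\mu$ for $\varphi\in H^1_0(U)$.
\item[\rm (ii)] If $r\leq1$ and $w\geq0$ is subharmonic in $B_r(x)\subset U$, then
\[
\esssup_{B_{r/2}(x)}w^2\leq Cr^{-n}\int_{B_r(x)}w^2d\mu .
\]
\item[\rm (iii)] A uniformly bounded sequence in $\Hl(U)$ whose gradients are bounded in $L^2_{\rm loc}$ has a subsequence which converges in $L^2_{\rm loc}(U,\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed a neighbourhood of $\overline U$ isometrically in a Euclidean space. Then $V$ becomes a varifold with locally bounded mean curvature which satisfies (\ref{ass:dens}). Assertion (i) is the Allard--Michael--Simon inequality \cite[Theorem 18.6]{Si}. Applied to $\varphi^2$, it gives
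\begin{equation}\label{eq:sob2}
\|\varphi\|_{2\chi}^2\leq C\big(r\|\nabla^V\varphi\|_2^2+r^{-1}\|\varphi\|_2^2\big),\qquad 0<r\leq1 .
\end{equation}
Moser's iteration with (\ref{eq:sob2}) gives (ii), because $\sum_{j\geq0}\chi^{-j}=n$. By \cite[Theorem B]{Me}, a sequence as in (iii) has a subsequence which converges locally in measure. Since it is uniformly bounded, it converges in $L^2_{\rm loc}$.
\end{proof}

\section{The regularity of the approximate solutions}\label{sec:reg}

We keep the notation of Section \ref{sec:approx}. For $0<\alpha<1/n$ put
\[
\theta:=\frac1n-\alpha,\qquad\Lambda:=K_0+1,\qquad R_0:=\min\Big\{R_1,\frac{\sqrt\theta}{4\Lambda}\Big\}.
\]
The varifold plays no role in this section.

\begin{prop}\label{prop:two}
Let $R\leq R_0$, $B=B_R$ and $u\in C^2(B)\cap C(\overline B)$. Suppose that for every $x\in B$ there are hyperplanes $P,Q\subset T_xM$ with
\begin{equation}\label{eq:trunc}
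\tr(P\nabla^2u(x))\geq0\geq\tr(Q\nabla^2u(x)).
\end{equation}
Suppose also that $|u(x)-u(y)|\leq Ld(x,y)$ for $x,y\in\partial B$. Then
\[
|u(x)-u(y)|\leq10LR^{1-\alpha}d(x,y)^\alpha,\qquad x,y\in\overline B .
\]
For a ball in $\R^{n+1}$ this holds with $\alpha=1/n$ and any radius.
\end{prop}

\begin{proof}
We may assume $L>0$. First we treat the case in which one point lies on the boundary. Fix $z\in\partial B$ and put $\ell=d(\cdot,z)^2+4(R^2-\rho^2)$. By (\ref{eq:hess}), $\nabla^2\ell\leq-g$. For $t>0$ the function
\[
u-u(z)-\tfrac L2(t+\ell/t)
\]
is nonpositive on $\partial B$. At an interior maximum $\nabla^2u$ would be negative definite, contrary to (\ref{eq:trunc}). So the function is nonpositive on $\overline B$. Optimizing in $t$, and applying the same argument to $-u$, we get $|u-u(z)|\leq L\sqrt\ell$. Since $\ell\leq10R\,d(\cdot,z)$, $d(\cdot,z)\leq2R$ and $\alpha\leq1/2$,
\begin{equation}\label{eq:bdry}
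|u(x)-u(z)|\leq5LR^{1-\alpha}d(x,z)^\alpha,\qquad x\in\overline B,\ z\in\partial B .
\end{equation}

Now put $N=10LR^{1-\alpha}$ and
\[
w(x,y)=1-\Lambda(\rho(x)^2+\rho(y)^2),\qquad\Phi(x,y)=u(x)-u(y)-N\,w(x,y)\,d(x,y)^\alpha .
\]
The choice of $R_0$ gives $1/2\leq w\leq1$. It suffices to show that $\Phi\leq0$. Suppose that $\Phi$ has a positive maximum at $(x,y)$. Then $x\neq y$, and $x,y\in B$ by (\ref{eq:bdry}).

Let $r=d(x,y)$. Identify $T_yM$ with $T_xM$ by parallel transport, and let $e$ be the unit tangent of the geodesic from $y$ to $x$. By (\ref{eq:trunc}) choose hyperplanes with
\[
\tr(P\nabla^2u(x))\geq0,\qquad\tr(Q\nabla^2u(y))\leq0 .
\]
Apply Lemma \ref{lem:coupling} to $P$, $Q$ and $e$. For each $i$ consider the curve $t\mapsto(\exp_x(t\lambda p_i),\exp_y(t\kappa q_i))$, and denote by primes the derivatives along it at $t=0$. Put $\sigma=\lambda^2+\kappa^2$. We use the first and second variation formulas for length, with the variation field which interpolates linearly between $\kappa q_i$ and $\lambda p_i$. They give
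\[
d'=\langle e,\zeta_i\rangle,\qquad d''\leq\frac{|\zeta_i|^2-\langle e,\zeta_i\rangle^2}r+K_0r\sigma .
\]
Hence
\[
(d^\alpha)''\leq\alpha r^{\alpha-2}\big(|\zeta_i|^2-(2-\alpha)\langle e,\zeta_i\rangle^2\big)+\alpha K_0r^\alpha\sigma .
\]
Summing over $i$ and using (\ref{eq:coupling}), we obtain
\begin{equation}\label{eq:drift}
\sum_i(d^\alpha)''\leq-\alpha\theta r^{\alpha-2}\sum_i\langle e,\zeta_i\rangle^2+n\alpha K_0r^\alpha\sigma .
\end{equation}
Moreover $w''\leq-\Lambda\sigma$ by (\ref{eq:hess}), and $(w')^2\leq8\Lambda^2R^2\sigma$. Therefore
\[
2w'(d^\alpha)'\leq\frac{\alpha\theta}2r^{\alpha-2}\langle e,\zeta_i\rangle^2+\frac{16\alpha\Lambda^2R^2}\theta\,r^\alpha\sigma .
\]
Since $1/2\leq w\leq1$ and $16\Lambda^2R^2\leq\theta$, these estimates yield
\[
\sum_i(w\,d^\alpha)''\leq n\sigma r^\alpha(\alpha K_0+\alpha-\Lambda)<0 .
\]
Consequently
\[
\sum_i\Phi''=\lambda^2\tr(P\nabla^2u(x))-\kappa^2\tr(Q\nabla^2u(y))-N\sum_i(w\,d^\alpha)''>0 ,
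\]
which is impossible at a maximum.

In $\R^{n+1}$ with $\alpha=1/n$, (\ref{eq:bdry}) holds for every radius. Suppose that $u(x)-u(y)-N|x-y|^\alpha$ is positive somewhere. For small $\varepsilon>0$ the function
\[
\Phi(x,y)=u(x)-u(y)-N|x-y|^\alpha+\varepsilon(|x|^2+|y|^2)
\]
then attains its maximum at a pair of distinct interior points. Now (\ref{eq:drift}) holds with $\theta=K_0=0$. Hence $\sum_i\Phi''\geq2n\varepsilon\sigma>0$, which is again impossible.
\end{proof}

\section{The case of the varifold (Proof of the main theorem)}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Uniqueness follows from (\ref{eq:poin}). Let $u_\delta\in C^\infty(\overline B)$ be the solution of
\[
\tr(a_\delta\nabla^2u_\delta)=0\ \mbox{ in }B,\qquad u_\delta=f\ \mbox{ on }\partial B
\]
(see \cite[Theorems 6.14 and 6.19]{GT}). Extend it by $f$ to a Lipschitz function on $B_{3R}$. The maximum principle gives $\sup_B|u_\delta|\leq\sup_B|f|$. By Lemma \ref{lem:approx}(i) and Proposition \ref{prop:two}, each $u_\delta$ satisfies (\ref{eq:holder}). So along a sequence $\delta\to0$ we have $u_\delta\to v$ uniformly on $B_{3R}$, where $v$ satisfies (\ref{eq:holder}) and equals $f$ outside $B$. It remains to show that $v$ is the solution on $V$.

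Put $E_\delta=\int_B\langle a_\delta\nabla u_\delta,\nabla u_\delta\rangle dz$, so that $\int_B|\nabla u_\delta|^2dz\leq\delta^{-1/2}E_\delta$. For a Lipschitz function $\varphi$ which vanishes on $\partial B$, the equation and Lemma \ref{lem:approx}(iii) give
\begin{equation}\label{eq:almost}
\Big|\int_B\langle a_\delta\nabla u_\delta,\nabla\varphi\rangle dz\Big|=\Big|\int_B\varphi\langle\dv a_\delta,\nabla u_\delta\rangle dz\Big|\leq C\delta^{1/4}E_\delta^{1/2}\sup|\varphi| .
\end{equation}
By (\ref{eq:m}), $\int_{B_{5R/2}}\langle a_\delta\nabla f,\nabla f\rangle dz\leq C$. Taking $\varphi=u_\delta-f$ in (\ref{eq:almost}) gives $E_\delta\leq CE_\delta^{1/2}$, so $E_\delta$ is bounded. By Lemma \ref{lem:approx}(iv), the gradients $\nabla^VJ_\delta u_\delta$ are bounded in $L^2(B_{2R},\mu)$. Since $J_\delta u_\delta\to v$ uniformly on $B_{2R}$, we conclude that $v\in\Hl(B_{2R})$.

The function $v-f$ is continuous and vanishes outside $B$. Its truncations $(v-f-t)_+-(f-v-t)_+$ have compact support in $B$, and they converge to $v-f$ in the Sobolev norm as $t\downarrow0$. Hence $v-f\in H^1_0(B)$.

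Finally let $\varphi\in C_c^\infty(B)$. By Lemma \ref{lem:approx}(ii), (iii) and (\ref{eq:m}),
\[
\int\langle a_\delta\nabla u_\delta,\nabla\varphi\rangle dz=-\int u_\delta\big(\tr(a_\delta\nabla^2\varphi)+\langle\dv a_\delta,\nabla\varphi\rangle\big)dz\longrightarrow-\int v\,\Delta_V\varphi\,d\mu .
\]
The left-hand side tends to $0$ by (\ref{eq:almost}). In view of (\ref{eq:ibp}), $v$ is harmonic in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
First let $h=0$. Fix $p\in\Sigma\cap\Omega$ and $\alpha=1/(2n)$, and take $R\leq R_0$ with $\overline{B_{3R}}\subset\Omega$. Choose $f_j\in C^\infty(M)$ with $f_j\to u$ and $\nabla^Vf_j\to\nabla^Vu$ in $L^2(B,\mu)$. Let $v_j$ be the solution with boundary data $f_j$ given by Theorem \ref{thm:holder}. Testing the equation for $u-v_j$ with $v_j-f_j$, we get
\[
\|\nabla^V(v_j-f_j)\|_{L^2(B)}\leq\|\nabla^V(u-f_j)\|_{L^2(B)}\to0 .
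\]
By (\ref{eq:poin}), $v_j\to u$ in $L^2(B,\mu)$. The function $|u-v_j|$ is subharmonic in $B$, so Lemma \ref{lem:known}(ii) gives $\esssup_{B_{R/2}}|u-v_j|\to0$. The $v_j$ are continuous and $\Sigma$ is the support of $\mu$. Hence they converge uniformly on $\Sigma\cap B_{R/2}$ to a continuous representative of $u$.

For general $h$ and small $r$, let $u_0\in H^1_0(B_r)$ solve $\Delta_Vu_0=h$ in $B_r$. It exists by (\ref{eq:poin}). Put $b=\|h\|_{L^\infty(B_r)}(r^2-\rho^2)/n$. By (\ref{eq:hess}), $\Delta_Vb\leq-\|h\|_{L^\infty(B_r)}$. Testing with $(\pm u_0-b)_+$ gives $|u_0|\leq b$. The function $u-u_0$ is harmonic in $B_r$, and so it is continuous. Thus the essential oscillation of $u$ at $p$ is at most $2r^2\|h\|_{L^\infty(B_r)}/n$ for all small $r$, and it vanishes. Since $p\in\Sigma\cap\Omega$ is arbitrary, $u$ has a continuous representative.
\end{proof}

The next lemma replaces the indecomposability assumed in the earlier works.

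\begin{lem}\label{lem:const}
Assume (\ref{ass:stat}) and (\ref{ass:dens}), and let $\Sigma\cap\Omega$ be connected. If $w\in\Hl(\Omega)$ and $\nabla^Vw=0$, then $w$ is constant $\mu$-a.e.
\end{lem}

\begin{proof}
For $t\in\R$ the functions $\min\{j(w-t)_+,1\}$ have zero gradient and converge to $1_{\{w>t\}}$. So this indicator function is harmonic. By Theorem \ref{thm:main}(i) it has a continuous representative. That representative takes only the values $0$ and $1$, and is therefore constant on $\Sigma\cap\Omega$. This holds for every $t$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We follow Moser's logarithmic method \cite{Mo}, arranged so that no scale-invariant Poincar\'e inequality is needed. The last step is a growth argument of Krylov--Safonov type. Below, $K$ denotes an arbitrary compact subset of $\Sigma\cap\Omega$, and the constants do not depend on $u$.

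Replacing $u$ by $u+\varepsilon$ and letting $\varepsilon\downarrow0$ at the end, we may assume that $\inf u>0$. Fix a compact set $D\subset\Omega$ with $\mu(D)>0$. Multiply $u$ by a constant so that $w=\log u$ has median $0$ on $D$. It suffices to show that $\sup_K|w|\leq C$.

Let $G>0$ be a smooth function on $\R$ with $|G'|\leq G/2$, and let $\varphi\in C_c^\infty(\Omega)$. Testing the equation with $\varphi^2G(w)/u$ gives
\[
\int\varphi^2(G-G')(w)|\nabla^Vw|^2d\mu=2\int\varphi\,G(w)\langle\nabla^Vw,\nabla^V\varphi\rangle d\mu .
\]
Hence
\begin{equation}\label{eq:log}
\int\varphi^2G(w)|\nabla^Vw|^2d\mu\leq16\int G(w)|\nabla^V\varphi|^2d\mu .
\end{equation}
With $G=1$ we get $\int_K|\nabla^Vw|^2d\mu\leq C$.

{\it Step 1. We have $\mu(K\cap\{|w|>t\})\to0$ as $t\to\infty$, uniformly in $u$.}
Otherwise there are $\varepsilon>0$ and normalized functions $w_j$ with $\mu(K\cap\{|w_j|>j\})\geq\varepsilon$. The functions $z_j=\max\{-1,\min\{w_j/j,1\}\}$ have gradients tending to $0$ in $L^2_{\rm loc}(\Omega)$. By Lemmas \ref{lem:known}(iii) and \ref{lem:const}, a subsequence converges in $L^2_{\rm loc}(\Omega)$ to a constant. This constant is $0$, because every $z_j$ has median $0$ on $D$. But $|z_j|=1$ on a subset of $K$ of measure at least $\varepsilon$, a contradiction.

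{\it Step 2. We have $\int_K|w|\,d\mu\leq C$.}
Let $B_r(x)$ have compact closure in $\Omega$, and put $r_j=(1+2^{-j})r/2$. For levels $t_{j+1}=t_j+h_j$ to be chosen, put $A_j=\mu(B_{r_j}(x)\cap\{|w|>t_j\})$. Take cutoff functions $\varphi_j$ supported in $B_{r_j}(x)$, equal to $1$ on $B_{r_{j+1}}(x)$, with $|\nabla\varphi_j|\leq C2^j$. Lemma \ref{lem:known}(i), applied to $\varphi_j\min\{(|w|-t_j)_+/h_j,1\}$, gives
\[
A_{j+1}^{(n-1)/n}\leq C_1\big(2^jA_j+1/h_j\big).
\]
Choose $\varepsilon=(2^nC_1)^{-n}$ and $h_j=2^{(n-1)j}/\varepsilon$. By Step 1 choose $t_0$ such that $A_0\leq\varepsilon$. Induction gives $A_j\leq\varepsilon2^{-nj}$. Therefore
\[
\int_{B_{r/2}(x)}|w|\,d\mu\leq t_0\,\mu(B_r(x))+\sum_{j\geq0}h_jA_j\leq C,
\]
and we cover $K$ by finitely many such balls.

{\it Step 3. For every $q<\infty$ we have $\int_K|w|^qd\mu\leq C$.}
For $q\geq1$ the function $G(t)=(t^2+q^2)^{q/2}$ satisfies $|G'|\leq G/2$. Apply Lemma \ref{lem:known}(i) to $\varphi^2G(w)$, and use the Cauchy--Schwarz inequality and (\ref{eq:log}). This gives
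\[
\|\varphi^2G(w)\|_{\chi}\leq C\int_{\operatorname{supp}\varphi}G(w)\,d\mu .
\]
So the assertion for $q$ and all $K$ implies the assertion for $\chi q$ and all $K$. We start from Step 2 and iterate.

{\it Step 4. Pointwise bounds.}
The function $(-w)_+$ is a convex function of $u$, and so it is subharmonic. Step 3 and Lemma \ref{lem:known}(ii) give $w\geq-C$ on $K$.

For the upper bound, let $K'\subset\Omega$ be a compact neighbourhood of $K$. By Step 3, $\mu(K'\cap\{u>2^k\})\leq Ck^{-2n}$ for $k\geq1$. Suppose that $x\in\Sigma$, $u(x)\geq2^{k+1}$ and $B_r(x)\subset K'$ with $r\leq1$. Lemma \ref{lem:known}(ii) for $(u-2^k)_+$ gives
\[
\tfrac12u(x)\leq u(x)-2^k\leq C\,(r^{-n}k^{-2n})^{1/2}\sup_{\Sigma\cap B_r(x)}u .
\]
Take $r=r_k:=C_2k^{-2}$, with $C_2$ so large that the factor in front of the supremum is at most $1/8$. Then there is $x'\in\Sigma\cap B_{r_k}(x)$ with $u(x')\geq2^{k+2}$.

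Choose $k_0$ such that $\sum_{k\geq k_0}r_k$ is less than $1$ and less than the distance from $K$ to $M\setminus K'$. If $u\geq2^{k_0+1}$ at a point of $K$, repeating the step above produces a sequence in $\Sigma\cap K'$ along which $u\to\infty$. This contradicts the continuity of $u$. Hence $u\leq2^{k_0+1}$ on $K$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
Let $T_t=e^{t\Delta_V}$ be the Markov semigroup of the Dirichlet form $\int|\nabla^Vu|^2d\mu$ on $H^1_0(M)$. The inequality (\ref{eq:sob2}) with $U=M$ implies that $T_t$ maps $L^2$ boundedly to $L^\infty$ for $t>0$. Since $\mu$ is finite, it follows that the spectrum is discrete, the eigenfunctions $\phi_j$ are bounded, and the series
\[
p_t(x,y)=\sum_je^{-\lambda_jt}\phi_j(x)\phi_j(y)
\]
converges uniformly for $t\geq t_0>0$ (see \cite[Sections 2.1 and 2.4]{Da}). By Theorem \ref{thm:main}(i) the $\phi_j$ are continuous. So $p_t$ is continuous, and the strong Feller property follows.

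By Lemma \ref{lem:const} the eigenvalue $0$ is simple, with a positive eigenfunction. Hence $T_t$ is positivity improving \cite[Theorem XIII.44]{RS}. Since $p_t\geq0$ and $\int p_t(x,\cdot)d\mu=1$ for every $x\in\Sigma$,
\[
p_{3t}(x,y)=\int p_t(x,\cdot)\,T_t[p_t(y,\cdot)]\,d\mu>0 .
\]
Finally, $|T_tf-f|\leq t\|\Delta_Vf\|_\infty$ for $f\in C^\infty(M)$. So $T_t$ is strongly continuous on $C(\Sigma)$.
\end{proof}

\begin{rem}\label{rem:ilm}
Let $V_1,V_2$ satisfy (\ref{ass:stat}) and (\ref{ass:dens}), and suppose that their supports satisfy ${\mathcal H}^{n-2}(\Sigma_1\cap\Sigma_2)=0$. By the bound $\mu(B_r(x))\leq Cr^n$, the intersection can be cut off locally with arbitrarily small energy on $V_1+V_2$. So the indicator function of $\Sigma_1$ is harmonic on $V_1+V_2$. Its continuous representative equals $1$ on $\Sigma_1$ and $0$ on $\Sigma_2$, and hence $\Sigma_1\cap\Sigma_2=\emptyset$. This is the maximum principle of \cite{Il}.
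\end{rem}

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard. On the first variation of a varifold. {\em Ann. of Math.}, 95:417--491, 1972.

\bibitem{BG} E.~Bombieri and E.~Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. {\em Invent. Math.}, 15:24--46, 1972.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II. Liouville theorem for immersed minimal surfaces in any codimension. arXiv:2605.15038, 2026.

\bibitem{Cr} M.~Cranston. Gradient estimates on manifolds using coupling. {\em J. Funct. Anal.}, 99:110--124, 1991.

\bibitem{Da} E.~B. Davies. {\em Heat kernels and spectral theory}. Cambridge University Press, 1989.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. {\em Elliptic partial differential equations of second order}. Springer, second edition, 1983.

\bibitem{Gu} Y.~Guo. Green functions on stationary varifolds. arXiv:2404.00119, 2024.

\bibitem{Il} T.~Ilmanen. A strong maximum principle for singular minimal hypersurfaces. {\em Calc. Var. Partial Differential Equations}, 4:443--467, 1996.

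\bibitem{IL} H.~Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. {\em J. Differential Equations}, 83:26--78, 1990.

\bibitem{Ke} W.~S. Kendall. Nonnegative Ricci curvature and the Brownian coupling property. {\em Stochastics}, 19:111--129, 1986.

\bibitem{Kr} N.~V. Krylov. Quasiderivatives and interior smoothness of harmonic functions associated with degenerate diffusion processes. {\em Electron. J. Probab.}, 9:615--633, 2004.

\bibitem{LR} T.~Lindvall and L.~C.~G. Rogers. Coupling of multidimensional diffusions by reflection. {\em Ann. Probab.}, 14:860--872, 1986.

\bibitem{Me} U.~Menne. Sobolev functions on varifolds. {\em Proc. Lond. Math. Soc.}, 113:725--774, 2016.

\bibitem{MS} J.~H. Michael and L.~M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. {\em Comm. Pure Appl. Math.}, 26:361--379, 1973.

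\bibitem{Mo} J.~Moser. On Harnack's theorem for elliptic differential equations. {\em Comm. Pure Appl. Math.}, 14:577--591, 1961.

\bibitem{Ne} R.~W. Neel. A martingale approach to minimal surfaces. {\em J. Funct. Anal.}, 256:2440--2472, 2009.

\bibitem{OA} OpenAI. A codimension-one bound for the singular set of a stationary integral varifold. Preprint, github.com/openai/math, 2026.

\bibitem{RS} M.~Reed and B.~Simon. {\em Methods of modern mathematical physics IV}. Academic Press, 1978.

\bibitem{Si} L.~Simon. {\em Lectures on geometric measure theory}. Australian National University, 1983.

\bibitem{Wi} N.~Wickramasekera. A general regularity theory for stable codimension 1 integral varifolds. {\em Ann. of Math.}, 179:843--1007, 2014.

\end{thebibliography}

\end{document}
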